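\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand\E{\mathbb E}
\newcommand\Pp{\mathbb P}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\Cc{\mathcal C}
\newcommand\Ff{\mathcal F}
\newcommand\Kk{\mathcal K}
\newcommand\Oo{\mathcal O}
\newcommand\im{\mathrm i}
\newcommand\diff{\mathop{}\!\mathrm d}
\newcommand\RV{\mathrm{RV}}
\newcommand\RC{\mathrm{RC}}
\newcommand{\nor}[1]{\lVert#1\rVert}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assump}{Assumption}
\newtheorem{cor}{Corollary}
\newtheorem{example}{Example}
\allowdisplaybreaks

\begin{document}

\title{Equivalence and singularity of laws for coupled KPZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

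\begin{abstract}
We study the coupled KPZ equation on the circle with an arbitrary coupling tensor and non-degenerate noise. Its stationary measure is Brownian under the trilinear condition, but is not known in general. We determine the law of the solution at a fixed time, and hence every stationary measure, up to equivalence. This law is always equivalent to that of an explicit quadratic polynomial in Gaussian variables. Two systems have equivalent laws if their noise covariances agree and their couplings differ by a trilinear tensor, and mutually singular laws in every other case. In particular, without the trilinear condition the solution is singular with respect to every Gaussian measure, on every interval. Singularity follows from a strongly consistent estimator built on realized cubic variations. For equivalence, we combine a control argument with a measure-preserving flow on the Fourier modes of the noise.
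\end{abstract}
\noindent\textbf{Keywords:} Coupled KPZ equation, Equivalence of measures, Realized variations, Stationary measure\\
\textbf{MSC Classification:} 60H17, 60G30, 62M40

\section{Introduction}
Coupled Kardar--Parisi--Zhang (KPZ) equations describe several interfaces whose growth speeds depend on each other's slopes. They were used in \cite{EK} to model lines moving in a random medium, and they are the basic equations of nonlinear fluctuating hydrodynamics for systems with several conservation laws, see \cite{FSS} and \cite{Spohn}.

Much of the theory of the scalar equation rests on the invariance of Brownian motion, proved in \cite{BG} and \cite{FQ}. For systems, a formal computation gives this invariance when the coupling tensor is totally symmetric, which is called the trilinear or cyclicity condition, cf.\ \cite{Spohn}. Funaki and Hoshino \cite{FH} constructed local solutions for all couplings and proved Brownian invariance in the trilinear case. Hairer and Mattingly \cite{HM} established the strong Feller property and, in the trilinear case, uniqueness of the stationary measure.

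Describing the stationary measure without the trilinear condition has remained open, see \cite[Section 1]{RDKS}, where it is studied numerically. As pointed out in \cite[Section 1.3]{FH}, the joint stationary law is unclear even for scalar KPZ equations with correlated noises, although every marginal is Brownian. The formal computation does not tell whether the measure has a density with respect to Brownian motion, or what should replace Brownian motion if it does not.

The existing results on such densities do not cover this equation. The time-shifted Girsanov method of \cite{MS} was extended in \cite{MRS} to singular Burgers equations, but stops short of the regularity of KPZ. Densities with respect to Gaussian measures were obtained in \cite{CHT} for the two-dimensional Navier--Stokes equations and in \cite{GK} for the scalar KPZ equation with a potential. In the opposite direction, \cite{HKN} gives a criterion for singularity for a class of scalar equations which excludes KPZ, and \cite{CC} proves non-Gaussianity in the Da Prato--Debussche regime.

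We solve the problem up to equivalence of measures, for every coupling. Section \ref{sec_est} shows that one spatial profile determines the noise covariance and the non-trilinear part of the coupling. Section \ref{sec_class} shows that these two quantities determine the null sets of the law, and gives an explicit reference measure. All proofs are collected in Section \ref{sec_proofs}.

The main difficulty lies in the second step, since the measures to be compared are in general singular to all Gaussian measures. We prove that adding a suitable independent Gaussian field to the solution does not change its null sets. Equivalence then reduces to finding a coupling with a sufficiently smooth error, and we obtain such a coupling from the equality of third moments.

We consider the $\R^d$-valued equation
\begin{align}
\left[
\begin{array}{ll}
\partial_th=\frac12\partial^2h+\frac12\Gamma(\partial h,\partial h)+\sigma\xi, &(t,x)\in(0,\infty)\times\T\\[2pt]
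h(0,x)=h_0(x),& x\in\T
\end{array}
\right],\label{eq_kpz}
\end{align}
where $\T=\R/\Z$, $\partial=\partial_x$, and $\xi$ has $d$ independent space-time white noises as components. The coupling $\Gamma(x,y)^\alpha=\sum_{\beta,\gamma}\Gamma^\alpha_{\beta\gamma}x^\beta y^\gamma$ is a symmetric bilinear map, and $A=\sigma\sigma^\top$ is the \emph{noise covariance}. We define the \emph{defect} $\Theta=\Theta(A,\Gamma)$ by
\begin{align}
\Theta^{\alpha\beta\gamma}:=2\Gamma^{\alpha\beta\gamma}-\Gamma^{\beta\gamma\alpha}-\Gamma^{\gamma\alpha\beta},\qquad
\Gamma^{\alpha\beta\gamma}:=\sum_{\beta',\gamma'}\Gamma^\alpha_{\beta'\gamma'}A^{\beta'\beta}A^{\gamma'\gamma}.\label{eq_defect}
\end{align}
The trilinear condition of \cite{FH} states that $\Gamma^{\alpha\beta\gamma}$ is symmetric in all three indices. This is equivalent to $\Theta=0$.

\section{Structure of the solution and observation scheme}\label{sec_setup}
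Let $e_k(x)=e^{2\pi\im kx}$, $\lambda_k=2\pi^2k^2$ and $L=\partial_t-\frac12\partial^2$. We write $P_t$ for the heat semigroup, $\Cc^r=B^r_{\infty,\infty}(\T)$ for the H\"older--Besov spaces, $H^r$ for the Sobolev spaces, and $fg=f\prec g+f\circ g+g\prec f$ for Bony's decomposition of a product.

\begin{assump}[Model]\label{ass_model}
The matrix $\sigma$ is invertible, and $h_0$ is a deterministic element of $\Cc^{r_0}$ for some $r_0\in(0,1/2)$.
\end{assump}

Fix a smooth, even, compactly supported probability density $\chi$. Let $\xi^\varepsilon$ be the spatial convolution of $\xi$ with $\chi^\varepsilon=\varepsilon^{-1}\chi(\cdot/\varepsilon)$, where $\xi$ is extended to negative times. We use the following facts from the construction in \cite[Theorems 1.1 and 2.1, Sections 2 and 3]{FH}. They hold for every $\kappa\in(1/3,1/2)$.
\begin{itemize}
\item[(S1)] For suitable constants $c^\varepsilon\in\R^d$, the solutions of $Lh^\varepsilon=\frac12\Gamma(\partial h^\varepsilon,\partial h^\varepsilon)-c^\varepsilon+\sigma\xi^\varepsilon$, $h^\varepsilon(0)=h_0$, converge in probability to a limit $h$. The convergence holds in $\Cc^{r_0}$, locally uniformly on a random interval $[0,T_*)$ with $T_*>0$. If $T_*<\infty$, then $h$ is unbounded in $\Cc^{r_0}$ on $[0,T_*)$. Both $h=h[\xi]$ and $T_*=T_*[\xi]$ are non-anticipating functionals of the noise.
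\item[(S2)] On $(0,T_*)$ we have $h=X+Y+W+R$, where
\begin{align*}
LX=\sigma\xi,\qquad LY=\tfrac12\wick{\Gamma(\partial X,\partial X)},\qquad LW=\Gamma(\partial Y,\partial X).
\end{align*}
These three processes are the limits of their analogues for $\xi^\varepsilon$, and their non-zero Fourier modes are stationary. The processes $X,Y,W,R$ are continuous in time with values in $\Cc^\kappa,\Cc^{2\kappa},\Cc^{1+\kappa},\Cc^{1+\kappa}$, respectively, and $LR$ is locally bounded in $\Cc^{\kappa-1}$.
\item[(S3)] Let $\Kk^\varepsilon$ be the stationary mean-zero solution of $L\Kk^\varepsilon=\partial X^\varepsilon$. Then $X^\varepsilon$, $\Kk^\varepsilon$, all components of $\partial\Kk^\varepsilon\circ\partial X^\varepsilon$, and $h^\varepsilon-X^\varepsilon$ converge in probability in $\Cc^\kappa$, $\Cc^{1+\kappa}$, $\Cc^{2\kappa-1}$ and $\Cc^{2\kappa}$, respectively, locally uniformly on $(0,T_*)$.
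\end{itemize}
The solution, killed at $T_*$, is a Markov process, see \cite[Theorem 5.3]{HM}. Since explosion is not excluded, we study the conditional laws
\begin{align*}
\mu_T:=\Pp\big(h(T)\in\cdot\,\big|\,T<T_*\big),\qquad T>0,
\end{align*}
on $C(\T,\R^d)$. Proposition \ref{prop_ref} shows that the conditioning event always has positive probability.

The Fourier coefficients $u_k$, $k\ne0$, of $\partial X$ are stationary Ornstein--Uhlenbeck processes. They are independent for different $|k|$ and satisfy $\E[u_k(t)u_k(s)^*]=e^{-\lambda_k|t-s|}A$. With $u_0=0$, we have
\begin{align}
(\partial Y)_k(t)=\sum_{l+m=k}\pi\im k\int_0^\infty e^{-\lambda_ks}\,\Gamma(u_l,u_m)(t-s)\diff s,\qquad k\neq0.\label{eq_Y}
\end{align}
The summand $(l,m)$ has a second moment of order at most
\begin{align}
\frac{k^2}{\lambda_k(\lambda_k+\lambda_l+\lambda_m)}=\Oo\Big(\frac1{k^2+l^2+m^2}\Big),\label{eq_Yterm}
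\end{align}
so that $\E|(\partial Y)_k|^2=\Oo(1/|k|)$. This places $Y$ on the border of $H^1$, the Cameron--Martin space of $X(T)$. Regularity alone therefore cannot decide between equivalence and singularity.

\begin{assump}[Observation scheme]\label{ass_obs}
For one time $T>0$ and one interval $I=[z,z+\ell]$ with $0<\ell\le1$, we observe the increments $\Delta_if=f(z+i\delta)-f(z+(i-1)\delta)$, $i=1,\ldots,n$, of $f=h(T)$. Here $\delta=\ell/n$, and $n\to\infty$ along the powers of two.
\end{assump}

\section{Estimation of the defect}\label{sec_est}
Squared increments identify $A$. To see $\Gamma$, we compare the product of an increment and the square of its right neighbour with the mirror image of this product. We define the realized variations
\begin{align*}
\RV_n(f)&:=\frac1\ell\sum_{i=1}^n\Delta_if(\Delta_if)^\top,\\
\RC_n^{\alpha\beta\gamma}(f)&:=\frac n{\ell^2}\sum_{i=1}^{n-1}\Big(\Delta_if^\alpha\,\Delta_{i+1}f^\beta\,\Delta_{i+1}f^\gamma-\Delta_{i+1}f^\alpha\,\Delta_if^\beta\,\Delta_if^\gamma\Big).
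\end{align*}
On a single grid, the signal and the fluctuations of $\RC_n(h(T))$ are both of order one. The fluctuations on grids of very different mesh are almost uncorrelated. We therefore average over all dyadic subgrids and set
\begin{align}
\hat\Theta_J(f):=\frac1{c_*J}\sum_{j=1}^J\RC_{2^j}(f),\qquad c_*:=\frac1{12}+\frac{\log(256/27)}{4\sqrt3\,\pi}\approx0.187.\label{eq_est}
\end{align}

\begin{prop}\label{prop_est}
Under Assumptions \ref{ass_model} and \ref{ass_obs}, almost surely on $\{T<T_*\}$ and for every $\eta>0$,
\begin{align*}
\RV_{2^J}(h(T))\longrightarrow A\qquad\text{and}\qquad\hat\Theta_J(h(T))=\Theta+\Oo(J^{-1/2+\eta}),\qquad J\to\infty.
\end{align*}
\end{prop}

Thus $(A,\Theta)$ can be read off from an arbitrarily short piece of one profile. The error bound is only logarithmic in the number $2^J$ of observations, in line with the borderline regularity of $Y$. Polynomial statistics with a logarithmically growing mean are also the tool used for the borderline case in \cite{HKN}. We compute the mean by a Riemann approximation of a spectral sum, a technique used for realized volatilities in \cite{BT} and, for multi-indexed sums, in \cite{Bossert}.

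\section{Reference measures and classification of the laws}\label{sec_class}
Let $(g_k)_{k\in\Z}$ and $(\tilde g_k)_{k\in\Z}$ be the Fourier coefficients of two independent $\R^d$-valued white noises on $\T$ with covariance $A$, and replace $g_0$ by $0$. We define
\begin{align}
B:=\sum_{k\ne0}\frac{g_k}{2\pi\im k}e_k,\qquad
Q_\Gamma:=\frac1{4\pi^2}\sum_{k\ne0}\sum_{l+m=k}\frac{\Gamma(g_l,g_m)}{k^2+l^2+m^2}e_k,\qquad
\zeta:=\sum_{k\in\Z}\frac{\tilde g_k}{(1\vee|k|)^{11/8}}e_k,\label{eq_ref}
\end{align}
and denote the law of $B+Q_\Gamma+\zeta$ by $\nu_{A,\Gamma}$. The field $B$ is a Brownian bridge with its spatial mean removed. If we take $g_k=u_k(T)$, then \eqref{eq_Y} shows that $\partial Q_\Gamma$ is the conditional expectation of $\partial Y(T)$ given $\partial X(T)$. We write $\mu\sim\nu$ if two measures have the same null sets.

\begin{prop}\label{prop_ref}
Under Assumption \ref{ass_model}, we have $\Pp(T<T_*)>0$ for every $T>0$, and
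\begin{align*}
\mu_T\sim\nu_{A,\Gamma'}\qquad\text{for every }\Gamma'\text{ with }\Theta(A,\Gamma')=\Theta(A,\Gamma).
\end{align*}
\end{prop}

Together with Proposition \ref{prop_est}, this yields our main result.

\begin{prop}\label{prop_class}
Let $\mu_T$ and $\mu'_{T'}$ belong to two systems $(\sigma,\Gamma,h_0)$ and $(\sigma',\Gamma',h_0')$ satisfying Assumption \ref{ass_model}, where $T,T'>0$.
\begin{itemize}
\item[(i)] If $(A,\Theta)=(A',\Theta')$, that is, if $A=A'$ and $\Gamma-\Gamma'$ is trilinear, then $\mu_T\sim\mu'_{T'}$.
\item[(ii)] Otherwise the two laws are mutually singular, and so are the laws of the increments on any interval.
\end{itemize}
\end{prop}

The class with $\Theta=0$ is the only one which is not singular to all Gaussian measures.

\begin{cor}\label{cor_gauss}
Under Assumption \ref{ass_model}, the following holds. If $\Gamma$ is trilinear, then $\mu_T$ is equivalent to the law of $B+\tilde g_0$. Otherwise, for every interval $I=[z,z+\ell]$, the law of $(f-f(z))|_I$ under $\mu_T$ is singular with respect to every Gaussian measure on $C(I,\R^d)$.
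\end{cor}

A stationary measure is an invariant probability measure for $h$ modulo additive constants, or equivalently for the Burgers field $\partial h$.

\begin{cor}\label{cor_stat}
For invertible $\sigma$, equation \eqref{eq_kpz} has at most one stationary measure. If it exists, it is equivalent to $\nu_{A,\Gamma}$ modulo constants, so that Proposition \ref{prop_class} and Corollary \ref{cor_gauss} apply to it.
\end{cor}

\begin{example}
Let $Lh^\alpha=\frac12(\partial h^\alpha)^2+(\sigma\xi)^\alpha$, $\alpha=1,2$, with noises of unit variance and correlation $\rho\in(-1,1)$. A stationary measure exists and has Brownian marginals, see \cite[Section 1.3]{FH}. Here $\Theta^{122}=2\rho(\rho-1)$. For every $\rho\ne0$, the joint stationary law is therefore singular to all Gaussian measures.
\end{example}

\begin{example}
The system
\begin{align*}
Lh^1=2p\,\partial h^1\partial h^2+\xi^1,\qquad Lh^2=q(\partial h^1)^2+(\partial h^2)^2+\xi^2
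\end{align*}
is the equal-viscosity case of the model in \cite{RDKS}. Its defect is determined by $\Theta^{211}=4(q-p)$. Hence the equivalence classes in the $(p,q)$-plane are exactly the lines parallel to the diagonal. These classes describe small scales, in contrast to the large-scale universality classes discussed in \cite{RDKS}.
\end{example}

Our results concern the setting of \cite{FH}, with periodic heights and a common viscosity. They give no formula for the densities, and we do not address the existence of stationary measures.

\section{Proofs}\label{sec_proofs}
We write $\nor{\cdot}_r$ for the norm of $\Cc^r$, $\nor{\cdot}_\infty$ for the supremum norm, and $\lesssim$ for an inequality up to a constant factor. The de la Vall\'ee Poussin mean $S_nf$ is a trigonometric polynomial of degree at most $2^{n+1}$ with $\nor{f-S_nf}_\infty\lesssim2^{-nr}\nor f_r$ for $r>0$. We fix the exponents
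\begin{align*}
\kappa=0.49,\qquad a=0.08,\qquad\varrho=0.52.
\end{align*}
The process $\sigma^{-1}h$ solves \eqref{eq_kpz} with the identity as noise matrix and with coupling $\sigma^{-1}\Gamma(\sigma\cdot,\sigma\cdot)$. The objects in \eqref{eq_defect}, \eqref{eq_est} and \eqref{eq_ref} transform covariantly under this change of variables. We thus assume from now on that $\sigma$ is the identity, so that $\Gamma^{\alpha\beta\gamma}=\Gamma^\alpha_{\beta\gamma}$.

\subsection{Proofs of Section \ref{sec_est}}
In this subsection all fields are evaluated at time $T$. We first compute the relevant third moments. Put $D_-f=f(0)-f(-\delta)$ and $D_+f=f(\delta)-f(0)$.

\begin{lemma}\label{lem_mean}
For $\omega\in\{-,+\}^3$ and $\delta\le1/2$, we have
\begin{align*}
\delta^{-2}\,\E\big[D_{\omega_1}Y^\alpha\,D_{\omega_2}X^\beta\,D_{\omega_3}X^\gamma\big]=\Gamma^\alpha_{\beta\gamma}M(\omega)+\Oo\big(\delta\log(1/\delta)\big),
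\end{align*}
where $M(-\omega)=-M(\omega)$, $M(-,+,+)=c_*$ and $M(+,-,+)=M(+,+,-)=-c_*/2$.
\end{lemma}
\begin{proof}
By \eqref{eq_Y} and Wick's formula,
\begin{align*}
\E\big[(\partial Y)^\alpha_{k_1}u^\beta_{k_2}u^\gamma_{k_3}\big]=\Gamma^\alpha_{\beta\gamma}\frac{\im k_1}{\pi(k_1^2+k_2^2+k_3^2)}
\end{align*}
if the $k_j$ are non-zero with sum zero, and the expectation vanishes otherwise. Let $\varphi(s)=\int_0^1e^{2\pi\im sx}\diff x$. On the plane $s_1+s_2+s_3=0$, define
\begin{align*}
\psi(s)=\frac{\im s_1}{\pi|s|^2}\prod_{j=1}^3\varphi(\omega_js_j),\qquad M(\omega)=\int\psi(s)\diff s_1\diff s_2.
\end{align*}
The left-hand side in the lemma equals $\Gamma^\alpha_{\beta\gamma}\delta^2\sum_k\psi(\delta k)$. At least two of the $|s_j|$ are comparable to $|s|$, and both $\varphi$ and $\varphi'$ are $\Oo((1+|\cdot|)^{-1})$. Hence
\begin{align*}
|\psi(s)|\lesssim|s|^{-1}(1+|s|)^{-2},\qquad|\nabla\psi(s)|\lesssim|s|^{-2}(1+|s|)^{-1}.
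\end{align*}
The lattice cells near the origin contribute $\Oo(\delta)$. The omitted lattice points on the lines $s_j=0$ contribute $\Oo(\delta\log(1/\delta))$, and so does the Riemann error $\delta\int_{|s|>\delta}|s|^{-2}(1+|s|)^{-1}$. This proves the expansion.

The substitution $s\mapsto-s$ gives $M(-\omega)=-M(\omega)$. Permuting the variables gives $M(+,-,+)=M(+,+,-)$ and, since $s_1+s_2+s_3=0$, also $M(-,+,+)+2M(+,-,+)=0$.

For $x\in\R^3$ with arithmetic mean $\bar x$, put $V(x)=\sum_j(x_j-\bar x)^2$. A Gaussian integral gives
\begin{align*}
\int e^{2\pi\im s\cdot x-2\pi^2|s|^2t}\diff s_1\diff s_2=\frac{e^{-V(x)/(2t)}}{2\sqrt3\,\pi t}.
\end{align*}
We differentiate in $x_1$ and integrate over $x\in[-1,0]\times[0,1]^2$ and $t>0$. This yields
\begin{align*}
M(-,+,+)=-\frac1{2\sqrt3\,\pi}\int_{[-1,0]\times[0,1]^2}\partial_{x_1}\log V(x)\diff x
=\frac1{2\sqrt3\,\pi}\Big(\int_{[1,2]^2}-\int_{[0,1]^2}\Big)\log(x^2-xy+y^2)\diff x\diff y.
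\end{align*}
The difference of integrals is $F(2,2)-2F(2,1)$, where $F(p,q)$ denotes the integral over $[0,p]\times[0,q]$. Cutting this rectangle along its diagonal gives $F(p,q)=pq(\log(pq)-1)+\frac12p^2\Lambda(q/p)+\frac12q^2\Lambda(p/q)$, with
\begin{align*}
\Lambda(r)=\int_0^r\log(1-s+s^2)\diff s=\big(r-\tfrac12\big)\log(1-r+r^2)-2r+\sqrt3\Big(\arctan\frac{2r-1}{\sqrt3}+\frac\pi6\Big).
\end{align*}
We find $F(2,2)-2F(2,1)=4\log2-\frac32\log3+\sqrt3\pi/6=2\sqrt3\,\pi c_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_est}]
Set $x_i=\delta^{-1/2}\Delta_iX$, $y_i=\delta^{-1}\Delta_iY$ and $r_i=\delta^{-1}\Delta_i(W+R)$. The components of $X$ are independent, and $\E[x_i^\alpha x_j^\alpha]=\mathbf 1_{\{i=j\}}-\delta$. In particular, the covariance matrix of the $x_i^\alpha$ is bounded by the identity. It follows that $\E|\RV_n(X)-A|^2\lesssim1/n$. Since $h-X\in\Cc^{2\kappa}$ has zero quadratic variation, the first assertion holds.

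We expand $\RC_n(h)$ by trilinearity and call a term negligible if its absolute value is almost surely summable over $n=2^j$. The terms with at most one factor $X$ are $\Oo(n^{2-5\kappa})$, hence negligible. In the other terms we rewrite the products of the $x_i$ as Wick products. The covariances which appear are the same for the two products in $\RC_n$, so the resulting corrections telescope in $i$. They are bounded by a constant times
\begin{align*}
n^{-1/2}(|x_1|+|x_n|)+n^{-1}(|y_1|+|y_n|+|r_1|+|r_n|),
\end{align*}
which is negligible. Three types of terms remain. We suppress component indices and write $p,q$ for indices at a fixed distance at most one from $i$.

\emph{Terms $n^{-1}\sum_ir_i\wick{x_px_q}$.} Split the sum into blocks of about $\sqrt n$ consecutive indices. Since $W+R\in\Cc^{1+\kappa}$ and $X\in\Cc^\kappa$, freezing $r_i$ on each block causes an error $\Oo(n^{-\kappa/2+1-2\kappa})$, which is negligible. The sum of $\wick{x_px_q}$ over a block has variance $\Oo(\sqrt n)$. The frozen sum is thus at most $\nor{\partial(W+R)}_\infty$ times a variable of expectation $\Oo(n^{-1/4})$, and is negligible too.

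\emph{Terms $n^{-1}\sum_iy_i\wick{x_px_q}$.} By Lemma \ref{lem_mean}, their total expectation is $c_*\Theta+\Oo(n^{-1}\log n)$. Let $f_i$ be the kernel of $y_i$ in the second Wiener chaos, viewed as a Hilbert--Schmidt operator, and let $\phi_p$ be the kernel of $x_p$. By \eqref{eq_Yterm}, we have $\nor{f_i}^2\lesssim\log n$.

The covariance of $y_i\wick{x_px_q}$ and $y_j\wick{x_{p'}x_{q'}}$ is a sum over pairings which link the two products. If $x_p$ and $x_q$ were both paired with $y_i$, there would be no link. So one of them, say $x_p$, is paired with the other product. By the Cauchy--Schwarz inequality, the pairing contributes at most
\begin{align*}
\nor{f_i}\Big(\nor{f_j\phi_p}+\nor{f_j}\big(|\langle\phi_p,\phi_{p'}\rangle|+|\langle\phi_p,\phi_{q'}\rangle|\big)\Big).
\end{align*}
The $\phi_p$ satisfy Bessel's inequality, so the sum of this bound over $i$ is $\Oo(\sqrt n\log n)$ for each $j$. The variance of the whole term is therefore $\Oo(n^{-1/2}\log n)$. Altogether, the terms of this type equal $c_*\Theta$ up to a negligible error.

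\emph{The terms with three factors $X$.} Their sum $C_n$ is $(n\ell)^{-1/2}$ times a sum of $\Oo(n)$ third-order Wick products. Let $n\le n'$ be powers of two. The covariance of two normalized increments from these grids is $\Oo(\sqrt{n/n'})$ if their cells are nested, and $\Oo((nn')^{-1/2})$ otherwise. Only $\Oo(n')$ pairs of summands involve nested cells, so
\begin{align*}
|\E[C_nC_{n'}]|\lesssim(nn')^{-1/2}\big(n'(n/n')^{3/2}+(nn')^{-1/2}\big)\lesssim n/n'.
\end{align*}
Hence $\E|\sum_{j\le J}C_{2^j}|^2\lesssim J$. Hypercontractivity and the Borel--Cantelli lemma give $\sum_{j\le J}C_{2^j}=\Oo(J^{1/2+\eta})$ almost surely, and the second assertion follows.
\end{proof}

\subsection{Proofs of Section \ref{sec_class}}
The proof of Proposition \ref{prop_ref} has three parts. We first steer the solution by an adapted shift of the noise. We then deduce that adding $\zeta$ preserves null sets. Finally, we couple $X(T)+Y(T)$ with $B+Q_{\Gamma'}$.

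Throughout, $T>0$ is fixed and $t_n=T-4^{-n}$ for $n\ge n_0$, where $n_0\ge1$ is such that $t_{n_0}\ge T/2$.

\subsubsection{Steering the solution}
We use the following estimates, see \cite[Lemmas 2.1 and 2.4]{GIP} and \cite[Appendix A]{MW}. Here $0<t\le1$.
\begin{align}
&\nor{f\prec g}_s\lesssim\nor f_\infty\nor g_s,\qquad\nor{f\prec g}_{r+s}\lesssim\nor f_r\nor g_s&&(r<0),\label{eq_B1}\\
&\nor{f\circ g}_{r+s}\lesssim\nor f_r\nor g_s&&(r+s>0),\label{eq_B2}\\
&\nor{(f\prec g)\circ b-f(g\circ b)}_{r+s+u}\lesssim\nor f_r\nor g_s\nor b_u&&(0<r<1,\ s+u<0<r+s+u),\label{eq_B3}\\
&\nor{P_t(f\prec g)-f\prec P_tg}_u\lesssim t^{(r+s-u)/2}\nor f_r\nor g_s&&(0<r<1,\ u\ge r+s).\label{eq_B4}
\end{align}
We also use the heat kernel bounds $\nor{P_tf}_s\lesssim t^{(r-s)/2}\nor f_r$ for $s\ge r$, $\nor{P_tf}_\infty\lesssim t^{r/2}\nor f_r$ for $r<0$, and $\nor{P_tf-f}_\infty\lesssim t^{r/2}\nor f_r$ for $0<r<2$. For functions on a time interval contained in $[0,T)$, put
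\begin{align*}
[f]_r:=\sup_t\nor{f(t)}_r+\sup_{s\ne t}\frac{\nor{f(t)-f(s)}_\infty}{|t-s|^{r/2}},\qquad
\mathcal N(w):=[\partial w]_a+\sup_t\,(T-t)^{(\varrho-a)/2}\nor{\partial w(t)}_\varrho.
\end{align*}
Interpolation gives $[\partial f]_a\lesssim[f]_{1+a}$. The first lemma is a deterministic paracontrolled estimate.

\begin{lemma}\label{lem_det}
For every $M$ there is $\tau_0>0$ with the following property. Let $\tau\le\tau_0$, $s_0=T-\tau$ and $t'\in(s_0,T)$. Let $b,c,\Kk$ be matrix-valued and $w,y$ vector-valued functions on $[s_0,t']\times\T$, all continuous in time with values in $C^\infty$. Suppose that $L\Kk=b$, that
\begin{align*}
\nor b_{\kappa-1},\quad\nor c_{2\kappa-1},\quad\nor\Kk_{1+\kappa},\quad\nor{\partial\Kk\circ b}_{2\kappa-1}\le M
\end{align*}
at all times and for all entries, and that
\begin{align*}
Ly=(b+c)q+\tfrac12\Gamma(q,q),\qquad q=\partial w+\partial y,\qquad w(s_0)=y(s_0)=0.
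\end{align*}
If $\mathcal N(w)\le\tau^{-1/20}$, then $[y]_{1+a}\le1$.
\end{lemma}
\begin{proof}
The constants below depend only on $M$ and $\Gamma$, and indices in paraproducts are contracted as in $bq$. Let $p=\partial y-q\prec\partial\Kk$ and $\Pi=\sup_t\nor{p(t)}_\varrho$. Then $Ly=q\prec b+b\circ\partial w+F$, where
\begin{align*}
F=b\prec q+b\circ(q\prec\partial\Kk)+b\circ p+cq+\tfrac12\Gamma(q,q).
\end{align*}
Since $a+2\kappa>1$ and $\varrho+\kappa>1$, the estimates \eqref{eq_B1}--\eqref{eq_B3} give
\begin{align}
\nor F_{\kappa+a-1}\lesssim[q]_a+[q]_a^2+\Pi,\qquad\nor{(b\circ\partial w)(t)}_\infty\lesssim\mathcal N(w)(T-t)^{-0.22}.\label{eq_F}
\end{align}
Duhamel's formula for $y$ and $\Kk$ yields
\begin{align*}
p(t)={}&\int_{s_0}^t\Big(\partial P_{t-s}(q\prec b)(s)-q(t)\prec\partial P_{t-s}b(s)\Big)\diff s-q(t)\prec\partial P_{t-s_0}\Kk(s_0)\\
&+\int_{s_0}^t\partial P_{t-s}(F+b\circ\partial w)(s)\diff s.
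\end{align*}
With $r=t-s$, the first integrand equals
\begin{align*}
\partial\big(P_r(q\prec b)-q\prec P_rb\big)(s)+\partial q(s)\prec P_rb(s)+\big(q(s)-q(t)\big)\prec\partial P_rb(s).
\end{align*}
By \eqref{eq_B4} and \eqref{eq_B1}, each of these terms has $\Cc^\varrho$-norm $\lesssim[q]_a\,r^{(\kappa+a-\varrho-2)/2}=[q]_a\,r^{-0.975}$. Since $q(s_0)=0$, we have $\nor{q(t)}_\infty\le[q]_a(t-s_0)^{a/2}$. The term containing $\Kk(s_0)$ is therefore $\lesssim[q]_a(t-s_0)^{0.025}$. In the last integral, $\nor{\partial P_rF}_\varrho\lesssim r^{-0.975}\nor F_{\kappa+a-1}$, and $T-s\ge r$ gives $\nor{\partial P_r(b\circ\partial w)(s)}_\varrho\lesssim\mathcal N(w)\,r^{-0.76-0.22}$. Thus
\begin{align*}
\Pi\lesssim\tau^{0.02}(\Lambda+\Pi),\qquad\Lambda:=[q]_a+[q]_a^2+\mathcal N(w),
\end{align*}
and $\Pi\lesssim\Lambda$ for small $\tau$.

It follows that $\nor{q\prec b+F}_{\kappa-1}\lesssim\Lambda$. Together with \eqref{eq_F}, we obtain for $s<t$ that
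\begin{align*}
\nor{y(t)-P_{t-s}y(s)}_{1+a}\lesssim\Lambda(t-s)^{(\kappa-a)/2},\qquad\nor{y(t)-P_{t-s}y(s)}_\infty\lesssim\Lambda(t-s)^{(1+\kappa)/2}.
\end{align*}
As $y(s_0)=0$ and $(\kappa-a)/2>1/5$, these bounds imply $[y]_{1+a}\lesssim\tau^{1/5}\Lambda$.

If $[y]_{1+a}\le1$, then $[q]_a\lesssim\tau^{-1/20}$ and hence $[y]_{1+a}\lesssim\tau^{1/10}$, which is at most $1/2$ for small $\tau_0$. This argument applies on every interval $[s_0,t]$ with $t\le t'$. Since $y$ is continuously differentiable in time with values in $C^\infty$, its norm on $[s_0,t]$ is continuous in $t$ and tends to zero as $t\downarrow s_0$. So it never reaches $1$.
\end{proof}

Given a filtration $(\Ff_t)$, we call a random function $\Phi$ \emph{foreseeable} on an event $\Omega_0$ if there are $\Ff_{t_n}$-measurable trigonometric polynomials $\Phi_n$ of degree at most $2^{n+1}$ such that
\begin{align*}
\sup_{n\ge n_0}2^{n(1+a)}\nor{\Phi-\Phi_n}_\infty<\infty\qquad\text{almost surely on }\Omega_0.
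\end{align*}
Foreseeable functions form a vector space. As in the time-shifted Girsanov method of \cite{MS} and \cite{MRS}, the next lemma matches only the value at time $T$.

\begin{lemma}\label{lem_steer}
Let $\xi$ be a white noise with respect to $(\Ff_t)$, and let $\Phi$ be foreseeable on $\Omega_0\subset\{T<T_*[\xi]\}$. For every $\eta>0$ there is an adapted process $v$, with $\int_0^T\nor{v(t)}_{L^2}^2\diff t$ bounded by a constant, such that
\begin{align*}
T<T_*[\xi+v]\qquad\text{and}\qquad h[\xi+v](T)=h[\xi](T)+\Phi
\end{align*}
on $\Omega_0$, outside an event of probability at most $\eta$.
\end{lemma}
\begin{proof}
We will apply Lemma \ref{lem_det} with $b=\Gamma(\partial X^\varepsilon,\cdot)$, $c=\Gamma(\partial h^\varepsilon-\partial X^\varepsilon,\cdot)$ and $\Kk=\Gamma(\Kk^\varepsilon,\cdot)$, all built from $\xi$. Let $\Omega_M\subset\Omega_0$ be the event on which the four norms of that lemma, taken uniformly over $[T/2,T]$, have limits less than $M$, and on which $\nor\Phi_\infty\le M$ and $\nor{\Phi-\Phi_n}_\infty\le M2^{-n(1+a)}$ for all $n$. By (S3), we can fix $M$ with $\Pp(\Omega_0\setminus\Omega_M)\le\eta$. Let $M_1=C_1(M+1)$, with a constant $C_1$ specified below. Let $N\ge n_0$ be large and $\tau=4^{-N}$.

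\emph{Construction.} We set $w=0$ on $[0,t_N]$ and $w_{N-1}=0$. For $n\ge N$ we choose an $\Ff_{t_n}$-measurable $w_n$, and let $w$ interpolate linearly from $w_{n-1}$ at time $t_n$ to $w_n$ at time $t_{n+1}$. We put
\begin{align*}
v=Lw,\qquad y=h[\xi+v]-h[\xi]-w.
\end{align*}
Once $v$ is known on $[0,t_n]$, it is bounded and adapted there. By Girsanov's theorem and (S1), $y(t_n)$ is then well defined whenever both solutions are alive at $t_n$. In that case we take
\begin{align}
w_n=\Phi_n-S_ny(t_n),\label{eq_wn}
\end{align}
provided that this choice satisfies
\begin{align}
\nor{w_N}_{1+a}\le M_1\quad(n=N),\qquad\nor{w_n-w_{n-1}}_\infty\le M_12^{-n(1+a)}\quad(n>N).\label{eq_adm}
\end{align}
In all other cases we take $w_n=w_{n-1}$.

Thus \eqref{eq_adm} always holds, and $w_n$ has degree at most $2^{n+1}$. Hence $\nor{w(t)}_{1+a}\lesssim M_1$. On $[t_n,t_{n+1}]$ with $n>N$, Bernstein's inequality gives
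\begin{align*}
\nor v_\infty\lesssim M_12^{n(1-a)},\qquad\nor{\partial_t\partial w}_\infty\lesssim M_12^{n(2-a)},\qquad\nor{\partial w}_\varrho\lesssim M_12^{n(\varrho-a)}.
\end{align*}
For $n=N$, the last bound still holds and the first two are replaced by $M_1/\tau$. Since $\sum_n4^{-n}4^{n(1-a)}<\infty$, the control $v$ is bounded in $L^2([0,T]\times\T)$. Moreover, $\mathcal N(w)\lesssim M_1\tau^{-a/2}$. As $a/2<1/20$, we can fix $N$ so large that $\tau\le\tau_0$ and $\mathcal N(w)\le\tau^{-1/20}$.

\emph{The control succeeds on $\Omega_M$.} The law of $\xi+v$ is equivalent to that of $\xi$. Along a subsequence $\varepsilon\to0$, the convergences in (S1) and (S3) therefore hold almost surely for both noises. Fix $t'<T\wedge T_*[\xi+v]$ with $t'>t_N$. For small $\varepsilon$, the function
\begin{align*}
y^\varepsilon=h^\varepsilon[\xi+v]-h^\varepsilon[\xi]-w*\chi^\varepsilon
\end{align*}
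solves the equation of Lemma \ref{lem_det} on $[t_N,t']$ with $w*\chi^\varepsilon$ in place of $w$, because the constants $c^\varepsilon$ cancel. We also have $\mathcal N(w*\chi^\varepsilon)\le\mathcal N(w)$. Letting $\varepsilon\to0$ gives $[y]_{1+a}\le1$ on $[t_N,t']$.

Consequently, $h[\xi+v]=h[\xi]+w+y$ is bounded in $\Cc^{r_0}$ up to time $T\wedge T_*[\xi+v]$. By (S1), this forces $T<T_*[\xi+v]$, and $[y]_{1+a}\le1$ on $[t_N,T]$. The right-hand side of \eqref{eq_wn} then differs from $\Phi-y(T)$ by $\Oo((M+1)2^{-n(1+a)})$ in the supremum norm. For $n=N$ it equals $\Phi_N$, and $\nor{\Phi_N}_{1+a}\lesssim M$. The constants in these two bounds do not depend on $N$ or $M_1$. If $C_1$ is large enough, induction shows that \eqref{eq_wn} is used for every $n$. Hence $w_n\to\Phi-y(T)$, which is the assertion.
\end{proof}

\subsubsection{Adding an independent Gaussian field}
Let $\mathsf G$ be the law of $\zeta$, whose Cameron--Martin space is $H^{11/8}$. Put $\Sigma=\{T<T_*[\xi]\}$ and $\mu=\Pp(\Sigma,\,h(T)\in\cdot)$.

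We realize $\zeta$ by rotating the noise into an independent copy $\tilde\xi$. A different splitting of the noise into independent parts is used in \cite{MRS}. For $k\ne0$, let $\theta_k=2\pi e|k|^{-3/8}$ and
\begin{align*}
\zeta_k=\theta_k\int_{-\infty}^{T-1/\lambda_k}e^{-\lambda_k(T-t)}\,\tilde\xi_k(\diff t).
\end{align*}
Let $\zeta_0$ be an independent standard normal vector. Each component of $\zeta_k$ has variance $|k|^{-11/4}$, so $\zeta=\sum_k\zeta_ke_k$ has law $\mathsf G$. For $K$ so large that $\theta_K\le1$, define
\begin{align*}
\xi'_k(\diff t)=\sqrt{1-\theta_k(t)^2}\,\xi_k(\diff t)+\theta_k(t)\,\tilde\xi_k(\diff t),\qquad
\theta_k(t)=\begin{cases}\theta_k,&|k|>K,\ t\le T-1/\lambda_k,\\0,&\text{otherwise}.\end{cases}
\end{align*}
Let $(\Ff_t)$ be generated by $\zeta_0$ and by $\xi,\tilde\xi$ up to time $t$. Then $\xi'$ is a white noise with respect to $(\Ff_t)$. In the next two lemmas, a prime marks the objects built from $\xi'$.

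\begin{lemma}\label{lem_fore}
The function $\Phi=h(T)+\zeta-h'(T)$ is foreseeable on $\Sigma\cap\Sigma'$.
\end{lemma}
\begin{proof}
We treat the terms in (S2) separately. Since $LR$ is bounded in $\Cc^{\kappa-1}$ and $R$ is bounded in $\Cc^{1+\kappa}$ near $T$, we have $\nor{R(T)-S_nR(t_n)}_\infty=\Oo(2^{-n(1+\kappa)})$ on $\Sigma$. Thus $R(T)$ and $R'(T)$ are foreseeable.

The other terms are translation invariant in law and lie in the first three Wiener chaoses. For each of them, we find approximations whose errors $D^{(n)}$ have the same two properties and satisfy
\begin{align}
\E|D^{(n)}_k|^2\lesssim(2^n\vee|k|)^{-7/2}.\label{eq_crit}
\end{align}
This suffices. The Fourier coefficients are uncorrelated, so the part with $|k|\le2^n$ has pointwise standard deviation $\Oo(2^{-5n/4})$, and the dyadic block $j\ge n$ has $\Oo(2^{-5j/4})$. Hypercontractivity and Bernstein's inequality give $\E\nor{D^{(n)}}_\infty\lesssim2^{-6n/5}$, and $6/5>1+a$.

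The $k$-th coefficient of $X(T)+\zeta-X'(T)$ is $\Ff_{t_n}$-measurable if $\lambda_k\le4^n$. For $|k|>K$ the contributions of $\tilde\xi$ cancel, and the variance is $\Oo(\theta_k^4/k^2)=\Oo(|k|^{-7/2})$. Keeping the modes with $\lambda_k\le4^n$ gives \eqref{eq_crit}.

For $U=Y'-Y$ and $U=W$, we approximate $U(T)$ by $\sum_{|k|\le2^n}e^{-\lambda_k(T-t_n)}U_k(t_n)e_k$. Then \eqref{eq_crit} follows from
\begin{align}
\E\Big|\int_t^Te^{-\lambda_k(T-s)}(LU)_k(s)\diff s\Big|^2\lesssim\big((T-t)\wedge\lambda_k^{-1}\big)^{7/4},\label{eq_duh}
\end{align}
used with $t=t_n$ for $|k|\le2^n$ and with $t=-\infty$ otherwise. By Fatou's lemma, it is enough to prove \eqref{eq_duh} uniformly for the mollified processes. It holds whenever the covariance of $(LU)_k$ at time lag $r$ is $\Oo(r^{-1/4})$ uniformly in $k$. For a Wick product, we may compute this covariance as if the two factors were independent, because symmetrizing a kernel does not increase its norm.

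We have $L(Y'-Y)=\frac12\wick{\Gamma(\partial X'-\partial X,\partial X'+\partial X)}$. The covariance of $u'_l-u_l$ at lag $r$ is at most $2\theta_l^2e^{-\lambda_lr}$, and that of $u'_m+u_m$ is bounded. Since $\sum_{l\ne0}\theta_l^2e^{-\lambda_lr}\lesssim r^{-1/4}$, we obtain \eqref{eq_duh} for $Y'-Y$.

The third chaos part of $(LW)_k$ is the Wick product, for which \eqref{eq_Yterm} gives the bound
\begin{align*}
\sum_{l\ne0,k}|k-l|^{-1}e^{-\lambda_lr}\lesssim r^{-1/4}\sum_{l\ne0,k}|k-l|^{-1}|l|^{-1/2}\lesssim r^{-1/4}.
\end{align*}
By \eqref{eq_Y}, the first chaos part is a fixed matrix applied to $\int_0^\infty m_k(s)u^\varepsilon_k(t-s)\diff s$, where
\begin{align*}
m_k(s)=\sum_{l\ne0}\hat\chi(\varepsilon l)^2\,(k-l)\,e^{-(\lambda_l+\lambda_{k-l})s}.
\end{align*}
It vanishes for $k=0$. The function $x\mapsto xe^{-2\pi^2x^2s}$ is odd and $1$-Lipschitz, so pairing $l$ with $-l$ gives $|m_k(s)|\lesssim|k|s^{-1/2}$. The inequality $\lambda_l+\lambda_{k-l}\ge\lambda_k/2$ gives $|m_k(s)|\lesssim s^{-1}e^{-\lambda_ks/4}$. Using the first bound for $s\le k^{-2}$ and the second otherwise, we get $\int_0^\infty|m_k|\lesssim1$. The first chaos part thus has bounded variance, and \eqref{eq_duh} holds for $W$. The same proof applies to $W'$.
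\end{proof}

\begin{lemma}\label{lem_smooth}
We have $\mu\sim\mu*\mathsf G$.
\end{lemma}
\begin{proof}
The event $\Sigma$ can be approximated in probability by events depending on finitely many Fourier modes of $\xi$. The noise $\xi'$ has the same law as $\xi$ and the same modes $|k|\le K$. Hence $\Pp(\Sigma\triangle\Sigma')\to0$ as $K\to\infty$.

Let $\mu(D)=0$. Apply Lemma \ref{lem_steer} to $\xi'$ and the function $\Phi$ of Lemma \ref{lem_fore}. On $\Sigma\cap\Sigma'$, up to probability $\eta$, the solution $h[\xi'+v]$ is alive at time $T$ and equals $h(T)+\zeta$ there. By Girsanov's theorem, the law of $\xi'+v$ is equivalent to that of $\xi$. Therefore $\Pp(\Sigma\cap\Sigma',\,h(T)+\zeta\in D)\le\eta$. Letting $\eta\to0$ and then $K\to\infty$ gives $(\mu*\mathsf G)(D)=0$.

Conversely, let $(\mu*\mathsf G)(D)=0$. Enlarge the filtration by making all of $\tilde\xi$ known from the start. Then $\xi$ is still a white noise and $-\Phi$ is still foreseeable. Lemma \ref{lem_steer} gives a control with $h[\xi+v](T)+\zeta=h'(T)$ on $\Sigma\cap\Sigma'$, up to probability $\eta$. Since $\zeta$ is now known at time zero, Girsanov's theorem shows that $(\xi+v,\zeta)$ and $(\xi,\zeta)$ have equivalent laws. Therefore $\Pp(\Sigma\cap\Sigma',\,h'(T)\in D)\le\eta$, and $\mu(D)=0$ follows as before.
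\end{proof}

\subsubsection{Coupling of quadratic Gaussian fields}
Let $H_k$, $k\ge1$, be real separable Hilbert spaces with finite-dimensional subspaces $V_k$ and orthogonal projections $\pi:H_k\to V_k$. Let $G=(G_k)$ be independent isonormal Gaussian processes on these spaces.

A \emph{triad} is a set $\{k,l,m\}$ of three distinct positive integers, one of which is the sum of the other two. A \emph{triadic field} $F$ assigns to each triad and each of its elements $k$ a bilinear map $F_{k;lm}:H_l\times H_m\to H_k$ with Hilbert--Schmidt norm $\Oo(1/\max(k,l,m))$. We identify $F_{k;ml}(z,y)$ with $F_{k;lm}(y,z)$ and put $F_k(G)=\sum_{\{l,m\}}F_{k;lm}(G_l,G_m)$, which is an orthogonal series converging in $L^2$. The \emph{symbol} of $F$ at a triad is the trilinear form
\begin{align*}
(x,y,z)\longmapsto\langle x,F_{k;lm}(y,z)\rangle+\langle y,F_{l;km}(x,z)\rangle+\langle z,F_{m;kl}(x,y)\rangle
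\end{align*}
on $H_k\times H_l\times H_m$.

The following proof bounds a truncated quadratic flow by its stationarity under a Gaussian measure, as in \cite{AC}. A nonlinearity which preserves a Gaussian measure is also used as a tool for comparison in \cite{CHT}.

\begin{lemma}\label{lem_couple}
Let $F,F'$ be triadic fields with values in the spaces $V_k$, whose symbols agree on $V_k\times V_l\times V_m$ for every triad. Then the laws of $(\pi G_k+F_k(G))_k$ and $(\pi G_k+F'_k(G))_k$ admit a coupling $(U,U')$ with
\begin{align*}
\E|U_k-U'_k|^2\lesssim k^{-2}\log(2k).
\end{align*}
\end{lemma}
\begin{proof}
Suppose first that all $H_k$ are finite-dimensional and that only finitely many triads contribute. The constants below depend only on the Hilbert--Schmidt bounds.

Let $\mathcal T$ be the symbol of $F-F'$ at a triad $k<l<m$, and let $\pi^\perp=1-\pi$. By assumption,
\begin{align*}
\mathcal T(x,y,z)=\mathcal T(\pi^\perp x,y,z)+\mathcal T(\pi x,\pi^\perp y,z)+\mathcal T(\pi x,\pi y,\pi^\perp z).
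\end{align*}
We view these three forms as bilinear maps with values in $V_k^\perp$, $V_l^\perp$ and $V_m^\perp$, and subtract them from the corresponding components of $F-F'$. This defines a triadic field $Z$ with vanishing symbol and $\pi Z=F-F'$.

The flow of $\dot g=Z(g)$ preserves $\sum_k|g_k|^2$, since the symbol vanishes. It preserves Lebesgue measure, since $Z_k$ does not depend on $g_k$. Started from $g(0)=G$, it therefore has the law of $G$ at all times. Put
\begin{align*}
U=\pi g(0)+F(g(0)),\qquad U'=\pi g(1)+F'(g(1)).
\end{align*}
Since $\pi Z=F-F'$, we have
\begin{align*}
U'-U=\int_0^1\big(\pi Z(g(s))-\pi Z(g(0))\big)\diff s+F'(g(1))-F'(g(0)).
\end{align*}
By stationarity, it suffices to bound the derivative along the flow of $\Psi_k$ at $G$, for $\Psi=\pi Z$ and $\Psi=F'$. This derivative is
\begin{align*}
\sum_{(l,m)}\sum_{\{p,q\}}\Psi_{k;lm}\big(Z_{l;pq}(G_p,G_q),G_m\big),
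\end{align*}
where $\{k,l,m\}$ and $\{l,p,q\}$ run over triads. By the Cauchy--Schwarz inequality and hypercontractivity, each summand has $L^2$-norm $\lesssim\max(k,l,m)^{-1}\max(l,p,q)^{-1}$.

For each $l$ there are boundedly many summands with $m\in\{p,q\}$. For these, $\max(l,p,q)\ge\frac12\max(k,l,m)$, so their total $L^2$-norm is $\lesssim\sum_l(k\vee l)^{-2}\lesssim1/k$. Every other summand is trilinear in three independent blocks $G_m,G_p,G_q$. Summands with different sets $\{m,p,q\}$ are orthogonal, and each set occurs at most six times. The second moment of their sum is thus
\begin{align*}
\lesssim\sum_l(k\vee l)^{-2}\sum_p(l\vee p)^{-2}\lesssim\sum_l(k\vee l)^{-2}\,l^{-1}\lesssim k^{-2}\log(2k).
\end{align*}

In the general case, keep the triads in $\{1,\ldots,N\}$ and restrict the maps to finite-dimensional subspaces which contain $V_k$ and increase to a dense subspace of $H_k$. The hypotheses are preserved, and the truncated fields converge in $L^2$ in each coordinate. The resulting couplings are tight in the product topology. Any weak limit has the required marginals and, by lower semicontinuity, satisfies the bound.
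\end{proof}

\subsubsection{Proofs of Propositions \ref{prop_ref} and \ref{prop_class} and of the corollaries}
\begin{proof}[Proof of Proposition \ref{prop_ref}]
We repeatedly use a consequence of the Cameron--Martin theorem. If $(U,U',\Omega_0)$ is independent of $\zeta$ and $U-U'\in H^{11/8}$ almost surely on the event $\Omega_0$, then
\begin{align}
\Pp(\Omega_0,\,U+\zeta\in\cdot)\sim\Pp(\Omega_0,\,U'+\zeta\in\cdot).\label{eq_CM}
\end{align}
A random function $f$ with $\E|(\partial f)_k|^2\lesssim k^{-2}\log(2|k|)$ belongs to $H^{11/8}$ almost surely.

Assume for now that $\Pp(\Sigma)>0$, and put $\Xi=X(T)+Y(T)$. We have $W(T)+R(T)\in\Cc^{1+\kappa}\subset H^{11/8}$ on $\Sigma$. Lemma \ref{lem_smooth} and \eqref{eq_CM} therefore give
\begin{align*}
\mu\sim\mu*\mathsf G\sim\Pp(\Sigma,\,\Xi+\zeta\in\cdot).
\end{align*}

Next we remove the event $\Sigma$. By \eqref{eq_Yterm}, deleting finitely many Fourier modes of $\xi$ changes $\Xi$ by an element of $H^{11/8}$. For a Borel set $D$, the event $\{\mathsf G(D-\Xi)>0\}$ is thus, up to null sets, a tail event of the independent sequence $(\xi_k)_{k\ge0}$. By Kolmogorov's law it has probability zero or one. Hence $\mu\sim\Pp(\Xi+\zeta\in\cdot)$.

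We now apply Lemma \ref{lem_couple}. Let $G_k$ be the restriction of $\xi$ to the spatial frequencies $\pm k$ and to times up to $T$. The variable $u_k(T)e_k+u_{-k}(T)e_{-k}$ is a standard Gaussian vector in the space of $\R^d$-valued functions with frequencies $\pm k$, equipped with the $L^2$ inner product. This identifies that space with a subspace $V_k$ of $H_k$, and the variable with $\pi G_k$.

Take $g_k=u_k(T)$ in \eqref{eq_ref}. Let $F$ and $F'$ consist of the terms of $\partial Y(T)$ and $\partial Q_{\Gamma'}$ for which $|k|,|l|,|m|$ are distinct. These are triadic fields by \eqref{eq_Yterm} and \eqref{eq_ref}. At most three terms are omitted for each $k$, each with second moment $\Oo(k^{-2})$. The omitted terms therefore change $Y(T)$ and $Q_{\Gamma'}$ only by elements of $H^{11/8}$.

Restricting $F_{k;lm}$ to $V_l\times V_m$ amounts to conditioning on $\partial X(T)$. This replaces $u_l(T-s)$ by $e^{-\lambda_ls}g_l$ in \eqref{eq_Y}, and produces the corresponding terms of $\partial Q_\Gamma$. On $V_k\times V_l\times V_m$, the symbol of $F-F'$ is thus
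\begin{align*}
-\frac{\im}{2\pi(k^2+l^2+m^2)}\sum k_1\;g_{k_1}\cdot(\Gamma-\Gamma')(g_{k_2},g_{k_3}),
\end{align*}
where the sum runs over $k_1+k_2+k_3=0$ with $\{|k_1|,|k_2|,|k_3|\}=\{k,l,m\}$, and the dot is bilinear. Since the defects agree, $\Gamma-\Gamma'$ is totally symmetric. Averaging over permutations replaces $k_1$ by $(k_1+k_2+k_3)/3=0$, so the symbol vanishes.

Lemma \ref{lem_couple} gives a coupling in which the mean-zero primitives of $U$ and $U'$ differ by an element of $H^{11/8}$. Applying \eqref{eq_CM} to this coupling, to the omitted terms and to the spatial mean of $\Xi$, we obtain $\Pp(\Xi+\zeta\in\cdot)\sim\nu_{A,\Gamma'}$. This proves the equivalence whenever $\Pp(T<T_*)>0$.

It remains to show that this probability is always positive. It is positive for small $T$, because $T_*>0$. Let $D_s$ be the set of initial conditions from which the solution survives beyond time $s$ with positive probability. These sets increase to $\Cc^{r_0}$ as $s\downarrow0$, so $\nu_{A,\Gamma}(D_s)>0$ for some $s>0$. If $\Pp(T<T_*)>0$, then $\mu_T(D_s)>0$ by the equivalence just proved. The Markov property then gives $\Pp(T+s<T_*)>0$, and induction concludes the proof.
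\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_class}]
In case (i), both laws are equivalent to $\nu_{A,\Gamma}$ by Proposition \ref{prop_ref}. In case (ii), Proposition \ref{prop_est} shows that the event $\{\RV_{2^J}\to A,\ \hat\Theta_J\to\Theta\}$ has probability one under $\mu_T$ and zero under $\mu'_{T'}$. This event depends only on the increments in $I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_gauss}]
If $\Theta=0$, we take $\Gamma'=0$ in Proposition \ref{prop_ref}. The variances of the $k$-th modes of $B+\zeta$ and $B+\tilde g_0$ have ratio $1+\Oo(|k|^{-3/4})$. These deviations are square summable, so the two laws are equivalent by Kakutani's theorem.

Let $\Theta\ne0$, and let $\mu^I$ be the law in the statement. Suppose that $\mu^I\wedge\mathcal G\ne0$ for a Gaussian measure $\mathcal G$. Then $\hat\Theta_J\to\Theta$ on a set of positive $\mathcal G$-measure. Every entry $p_J$ of $\hat\Theta_J-\Theta$ is a polynomial of degree at most three in a Gaussian vector. The inequality of Carbery and Wright \cite{CW} states that $\mathcal G(|p|\le\eta\nor p_{L^2(\mathcal G)})\le C\eta^{1/3}$ for every non-zero polynomial $p$ of this kind, with an absolute constant $C$. It follows that $p_J\to0$ in $L^2(\mathcal G)$.

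Four independent copies $h_1,\ldots,h_4$ of $h$ solve a system \eqref{eq_kpz} in $\R^{4d}$ whose defect is block diagonal. By Proposition \ref{prop_est} and trilinearity, $\hat\Theta_J(\frac12(f_1+f_2+f_3-f_4))\to\Theta/4$ almost surely under $(\mu^I)^{\otimes4}$. This linear combination maps $\mathcal G^{\otimes4}$ to $\mathcal G$, since it preserves mean and covariance. Both product measures dominate $(\mu^I\wedge\mathcal G)^{\otimes4}\ne0$. Hence $\hat\Theta_J\to\Theta/4$ on a set of positive $\mathcal G$-measure, which contradicts the convergence to $\Theta$ in $L^2(\mathcal G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_stat}]
A stationary measure is a mixture of the laws at time $T=1$ over initial conditions. By Proposition \ref{prop_ref}, it is equivalent to $\nu_{A,\Gamma}$ modulo constants. If there were two distinct stationary measures, the normalized positive and negative parts of their difference would be stationary and mutually singular. This is impossible, since both would be equivalent to the same measure.
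\end{proof}

\end{document}
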